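\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Haus}{\mathscr H}
\newcommand{\Leb}{\mathscr L}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Jac}{Jac}

\title{On sets with unit Hausdorff density\\ in uniformly smooth Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\paragraph*{Abstract}
We prove that a set of positive and finite $\Haus^\alpha$-measure in a uniformly smooth Banach space has unit density almost everywhere only if $\alpha$ is an integer and the set is rectifiable. In particular, the theorem of Besicovitch, Marstrand and Mattila holds for every $C^1$ norm on $\R^n$. Neither strict convexity nor finite dimension is required, and it is enough that the lower density be close to $1$. The proof applies to a larger class of spaces, which also contains the uniformly convex ones.

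\section{Introduction}

Let $\Haus^\alpha$ be the Hausdorff measure built from the set function $(\diam S)^\alpha$. A set $E$ in a metric space is \textbf{$m$-rectifiable} when countably many Lipschitz images of subsets of $\R^m$ cover $\Haus^m$-almost all of it. B.~Kirchheim \cite{Ki} showed that a rectifiable set of finite measure satisfies
\[
\Theta^m(E,x):=\lim_{r\to0}\frac{\Haus^m(E\cap B(x,r))}{(2r)^m}=1
\qquad\text{for $\Haus^m$-almost every }x\in E.
\]
In Euclidean space the converse is a classical result \cite{Be,Ma1,Ma2,Mat}.

\begin{theorem}[Besicovitch, Marstrand, Mattila]\label{thm:euclid}
If a subset $E$ of Euclidean space has positive and finite $\Haus^\alpha$-measure and $\Theta^\alpha(E,\cdot)=1$ almost everywhere on $E$, then $\alpha$ is an integer and $E$ is $\alpha$-rectifiable.
\end{theorem}

It has long been asked how far this depends on the Euclidean metric. D.~Preiss and J.~Ti\v ser \cite{PT} proved it in all metric spaces for $\alpha=1$. A.~Julia and A.~Merlo \cite{JM} proved it in homogeneous groups with a smooth-box norm, by reduction to Theorem~\ref{thm:euclid}. They single out non-Euclidean norms on $\R^n$ as an open case.

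The Euclidean proof rests on a reflection property. In a blow-up of $E$, each point of a sphere has a diametrically opposite point on that sphere. If the norm is strictly convex, the blow-up is therefore symmetric about each of its points, and so it is a plane. This method was carried to infinite dimensions by M.~Chleb\'\i k (see the account in \cite{PT}), and strictly convex norms on $\R^n$ were studied by B.~Wilson \cite{Wi}. It breaks down when the unit sphere contains segments. For instance, there are smooth norms on $\R^m\times\R$ with $\|(x,t)\|=|x|$ for $|t|\le|x|$. The graph of any $1$-Lipschitz function is then isometric to $\R^m$, although it need have no symmetry.

We give a different argument, which works in the following class of spaces, introduced in \cite{KSSW}.

\begin{definition}\label{def:uacs}
A real Banach space $X$ is \textbf{uniformly alternatively convex or smooth} (uacs) if there is a continuous nondecreasing function $\omega$ with $\omega(0)=0$, called a \textbf{modulus} of $X$, such that
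\[
\|a+b\|\ge2-\theta\quad\text{and}\quad\xi(a)\ge1-\theta
\qquad\Longrightarrow\qquad\xi(b)\ge1-\omega(\theta)
\]
for all unit vectors $a,b\in X$ and all $\xi\in X^*$ with $\|\xi\|\le1$.
\end{definition}

Uniformly convex spaces are uacs, because $a$ and $b$ are then close. Uniformly smooth spaces are uacs, because $\xi$ is then close to the functional which norms $a+b$. The $\ell^2$-sum of two uacs spaces is uacs \cite{Ha}, and this gives examples which are neither smooth nor strictly convex. Our main result is the following, where $\Theta_*^\alpha$ is the lower density.

\begin{theorem}\label{thm:main}
For every $\alpha>0$ and every modulus $\omega$ there is $\sigma<1$ with the following property. Let $X$ be a uacs space with modulus $\omega$, and let $E\subset X$ be a Borel set with $0<\Haus^\alpha(E)<\infty$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $\alpha\in\N$ and $E$ is $\alpha$-rectifiable;
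\item[(ii)] $\Theta^\alpha(E,x)=1$ for $\Haus^\alpha$-almost every $x\in E$;
\item[(iii)] $\Theta_*^\alpha(E,x)\ge\sigma$ for $\Haus^\alpha$-almost every $x\in E$.
\end{itemize}
In particular this holds in every uniformly smooth Banach space, and for every norm on $\R^n$ which is differentiable away from the origin.
\end{theorem}

We claim no novelty for the uniformly convex case. In the general case blow-ups need not be planes, and we do not classify them. The proof uses three observations instead.

First, balls in a blow-up maximize measure among sets of given diameter. By Kantorovich duality this gives a measure preserving rule for prolonging chords. In a uacs space, repeated prolongation produces straight lines. A trace identity shows that almost every point lies on lines in exactly $\alpha$ independent directions. Hence $\alpha$ is an integer and all blow-ups are rectifiable.

This alone does not make $E$ rectifiable, since holes could appear along a sparse sequence of scales. The second observation is that a blow-up which is close to a normed space at one scale has no holes at any smaller scale. The Borsuk--Ulam theorem shows that every direction seen at the large scale is available at every point. One can then descend along convex functions, and this makes small balls highly connected.

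Finally, closeness to a normed space might be lost gradually over many scales. To prevent this we choose, among all the normed blow-ups of $E$, one which maximizes a suitable Jacobian. In the absence of holes any departure from it costs a definite amount of measure, so departures are rare.

Several ingredients have well known models. The trace identity imitates the use of the stress tensor for anisotropic varifolds, see \cite{DDG}. Maps obtained by averaging $1$-Lipschitz functions were used to compare volumes by Burago and Ivanov \cite{BI}. The final stopping time argument is in the style of David and Semmes \cite{DS}, and deriving rectifiability from the absence of holes is also the strategy of Bate \cite{Ba}.

Section~\ref{sec:prelim} introduces the blow-ups. Sections~\ref{sec:lines} and~\ref{sec:top} develop the first two observations, and Section~\ref{sec:proof} contains the third together with the proof of Theorem~\ref{thm:main}. Section~\ref{sec:groups} gives an application to homogeneous groups. Section~\ref{sec:disc} discusses the norms which the method does not reach.

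\section{Preliminaries}\label{sec:prelim}

Closed and open balls are denoted by $B(x,r)$ and $U(x,r)$. A functional $\xi$ \textbf{norms} a vector $a\ne0$ if $\|\xi\|=1$ and $\xi(a)=\|a\|$. A \textbf{chord} of a set is a nonzero difference of two of its points.

\begin{definition}[Alignment]
For nonzero vectors put $\hat a=a/\|a\|$, and write $a\sim_\theta b$ if $\|\hat a+\hat b\|\ge2-\theta$.
\end{definition}

Clearly $\|\hat a-\hat b\|\le\theta$ implies $a\sim_\theta b$. In a space with modulus $\omega$ the following also hold.
\begin{itemize}
\item[(A1)] If $a\sim_\theta b$ and $b\sim_\theta c$, then $a\sim_{2\omega(\theta)}c$. To see this, apply a functional norming $b$.
\item[(A2)] If $\|a+b\|=\|a\|+\|b\|$ with $a,b\neq0$, then $a\sim_0b$, and $a$ and $b$ are normed by exactly the same functionals.
\end{itemize}
For small $\theta$ one cannot have both $a\sim_\theta b$ and $a\sim_\theta-b$. Thus uacs spaces are uniformly non-square, and hence reflexive \cite{Ja}. By the Hahn--Banach theorem, Definition~\ref{def:uacs} is a condition on two-dimensional subspaces. It therefore passes, with the same modulus, to subspaces and ultraproducts.

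\begin{definition}[Isodiametric spaces]
A complete metric space $Y$ with a Borel measure $\mu$ is \textbf{$\alpha$-isodiametric} if
\[
\mu(B(x,r))=(2r)^\alpha\qquad\text{and}\qquad\mu(S)\le(\diam S)^\alpha
\]
for all $x\in Y$, $r>0$ and all Borel sets $S$. Such a space is doubling, so its closed balls are compact.
\end{definition}

In Theorem~\ref{thm:main}, (i)$\Rightarrow$(ii) is Kirchheim's theorem and (ii)$\Rightarrow$(iii) is trivial. We prove (iii)$\Rightarrow$(i) by contradiction. \emph{Until the end of Section~\ref{sec:proof} we suppose that there are sets $E_j\subset X_j$, in spaces with modulus $\omega$, which violate (i) and have lower density greater than $1-1/j$ almost everywhere.}

Put $\mu_j=\Haus^\alpha\llcorner E_j$. We use two density theorems, valid in any metric space \cite[2.10.18, 2.10.19]{Fe}. At almost every $x\in E_j$, the upper limit of $\mu_j(S)/(\diam S)^\alpha$ over sets $S\ni x$ with $\diam S\to0$ is at most $1$. At almost every point of a Borel set $K$, the set $E_j\setminus K$ has density $0$. By the first theorem there are compact sets $K_j\subset E_j$ of positive measure and numbers $R_j>0$ such that
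\begin{equation}\label{eq:K}
\mu_j(B(x,r))\ge(1-\tfrac1j)(2r)^\alpha,\qquad
\mu_j(S)\le(1+\tfrac1j)(\diam S)^\alpha
\end{equation}
whenever $x\in K_j$, $S\ni x$ and $r,\diam S\le R_j$. If $\alpha\in\N$, we take $K_j$ inside the purely unrectifiable part of $E_j$.

\begin{definition}[Good balls]
A ball $B(x,r)$ with $x\in K_j$ is \textbf{$\varepsilon$-good} if
\[
1/j\le\varepsilon,\qquad r\le\varepsilon R_j,\qquad
\mu_j\big(B(x,r/\varepsilon)\setminus K_j\big)\le\varepsilon r^\alpha .
\]
Its \textbf{rescaling} is the space $K_j$ with distance divided by $r$, measure $r^{-\alpha}\mu_j\llcorner K_j$ and base point $x$. We let $\T$ be the class of pointed measured Gromov--Hausdorff limits of rescalings of $\varepsilon_i$-good balls with $\varepsilon_i\to0$.
\end{definition}

\begin{proposition}\label{prop:T}
Every such sequence of rescalings has a convergent subsequence. The class $\T$ is nonempty, and it is closed under limits, rescaling and change of base point. Each $Y\in\T$ is $\alpha$-isodiametric and is isometric to a closed subset of a separable Banach space with modulus $\omega$.
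\end{proposition}

\begin{proof}
Good balls exist by the second density theorem. By \eqref{eq:K}, the cardinality of a $\delta$-separated subset of the ball of radius $R$ in the rescalings is eventually bounded in terms of $R/\delta$. The masses of these balls are bounded too, so Gromov's compactness theorem applies. The mass outside $K_j$ disappears in the limit, and \eqref{eq:K} becomes the isodiametric property. Changing the radii by a fixed factor, or moving the centres within $K_j$ by a bounded multiple of the radii, gives another admissible sequence. Closure under limits follows by a diagonal argument. Finally, $Y$ embeds isometrically in an ultraproduct of the $X_j$, and we pass to its closed linear span.
\end{proof}

We realize convergent sequences inside a common metric space. Then $1$-Lipschitz functions on the rescalings which vanish at the base points subconverge to a $1$-Lipschitz function on $Y$. Conversely, by McShane's extension, every $1$-Lipschitz function on $Y$ is a limit of $1$-Lipschitz functions on the rescalings.

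We shall need the following criterion.

\begin{theorem}[Bate--Li {\cite[Theorem 1.2]{BL}}]\label{thm:BL}
Let $\mu$ be a Radon measure on a complete separable metric space, with positive lower and finite upper $m$-density almost everywhere. Suppose that almost all of the space is covered by countably many Borel sets $A$ such that $\mu\llcorner A$ has $m$ independent Alberti representations. Then $\mu$-almost all of the space is covered by countably many Lipschitz images of subsets of $\R^m$.
\end{theorem}

The hypothesis on $A$ means that there are a Lipschitz map $\varphi$ into $\R^m$ and linearly independent cones $C_1,\dots,C_m\subset\R^m$ with the following property. For each $i$, the measure $\mu\llcorner A$ is absolutely continuous with respect to a superposition of length measures on bi-Lipschitz curve fragments $\gamma$ satisfying $(\varphi\circ\gamma)'\in C_i\setminus\{0\}$ almost everywhere.

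\section{Lines in isodiametric spaces}\label{sec:lines}

In this section $(Y,\mu)$ is an $\alpha$-isodiametric subset of a separable Banach space $X$ with modulus $\omega$. We start with the usual antipodal argument, whose first part is purely metric.

\begin{lemma}\label{lem:prolong}
For distinct $x_0,x_1\in Y$ there is $x_2\in Y$ with $d(x_1,x_2)=d(x_0,x_1)=\frac12d(x_0,x_2)$. Moreover, for every $k\ge1$ there is $x_k\in Y$ with
\[
\|x_k-x_0\|=k\|x_1-x_0\|\qquad\text{and}\qquad x_k-x_0\sim_0x_1-x_0 .
\]
\end{lemma}

\begin{proof}
Let $r=d(x_0,x_1)$, and suppose that no point of the compact set $B(x_1,r)$ is at distance $2r$ from $x_0$. For small $\varepsilon$, the disjoint union $B(x_1,r-2\varepsilon)\cup B(x_0,\varepsilon)$ then has diameter at most $2(r-2\varepsilon)$, and its measure is too large. This gives $x_2$. Repeat the construction with $x_1,x_2$, and so on. By (A2), a functional which norms $x_1-x_0$ norms every $x_{k+1}-x_k$.
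\end{proof}

The prolongation can also be made to preserve measure. For $x\in Y$ and $t>0$ define the probability measure
\[
m_{x,t}=c_t\,e^{-t\|z-x\|}\,\mu(dz).
\]
The constant $c_t$ and the distribution of $\|z-x\|$ do not depend on $x$. In particular
\begin{equation}\label{eq:moment}
t\int\|z-x\|\,dm_{x,t}(z)=\alpha .
\end{equation}

\begin{lemma}\label{lem:coupling}
There is a probability measure $\pi_{x,t}$ on $Y\times Y$, with both marginals equal to $m_{x,t}$, such that $\|z-z'\|=\|z-x\|+\|x-z'\|$ for $\pi_{x,t}$-almost every $(z,z')$. It can be chosen to depend measurably on $x$.
\end{lemma}

\begin{proof}
Write $m=m_{x,t}$ and $d_x=\|\cdot-x\|$. By Kantorovich duality \cite[Theorem 5.10]{Vi} and symmetry, the maximum of $\int\|z-z'\|\,d\pi$ over couplings of $m$ with itself equals the infimum of $2\int h\,dm$ over Borel functions with $h(z)+h(z')\ge\|z-z'\|$.

For such an $h$ the set $\{h\le r\}$ has diameter at most $2r$, so $\mu\{h\le r\}\le\mu\{d_x\le r\}$ for every $r$. Hence $\int e^{-th}d\mu\le\int e^{-td_x}d\mu$, that is, $\int e^{-t(h-d_x)}dm\le1$. Jensen's inequality gives $\int h\,dm\ge\int d_x\,dm$. An optimal coupling thus satisfies
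\[
\int\|z-z'\|\,d\pi\ge\int\big(d_x(z)+d_x(z')\big)\,d\pi,
\]
and the triangle inequality is an equality almost everywhere. The set of pairs $(x,\pi)$ with the required properties is closed and has compact sections, so it admits a Borel selection.
\end{proof}

\begin{proposition}\label{prop:rect}
The number $\alpha$ is an integer and $Y$ is $\alpha$-rectifiable.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the unit ball of $X^*$ with the weak* topology, and let $(e_i)$ be dense in the unit sphere of $X$. For $a\ne0$ let $J(a)$ be the unique minimizer of $\sum2^{-i}\xi(e_i)^2$ among the functionals norming $a$. The map $J$ is Borel. By (A2), $J(a)=J(b)$ whenever $\|a+b\|=\|a\|+\|b\|$.

\emph{Step 1: a measure on lines.} The measure $M_t=\mu(dx)\,m_{x,t}(dz)$ is symmetric. Distribute $(x_0,x_1)$ according to $M_t$. Given $x_0,\dots,x_k$, choose $x_{k+1}$ from $\pi_{x_k,t}$ conditioned on its first coordinate being $x_{k-1}$. This defines a $\sigma$-finite, shift invariant measure on sequences, for which every pair $(x_k,x_{k+1})$ has distribution $M_t$. By Lemma~\ref{lem:coupling}, the functional $\xi=J(x_{k+1}-x_k)$ does not depend on $k$.

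The polygonal curve through the $x_k$ has infinite length almost everywhere. Indeed, by Fatou's lemma, the sequences which stay in a ball $B$ and whose steps tend to zero have measure at most $M_t\{x\in B,\ \|z-x\|<\varepsilon\}$ for every $\varepsilon>0$. Parametrize this curve by arclength and call it $\gamma$.

Let $\Gamma$ be the space of $1$-Lipschitz curves $[0,\infty)\to X$, with locally uniform convergence. Let $\Pi_t$ be the measure on $\Gamma\times\mathcal B$ obtained by integrating
\[
t\int_0^{\|x_1-x_0\|}\delta_{(\gamma(u+\cdot),\,\xi)}\,du
\]
over all sequences. As the suspension of an invariant measure, $\Pi_t$ is invariant under the shifts $\gamma\mapsto\gamma(s+\cdot)$. Let $\chi\colon X\to\R$ be Lipschitz with bounded support, and let $H$ be a bounded Borel function. Since the steps have size $1/t$ with exponential tails,
\begin{equation}\label{eq:Pi}
\int\chi(\gamma(0))H(\dot\gamma(0),\xi)\,d\Pi_t
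=t\int\chi(x)\,\|z-x\|\,H\big(\widehat{z-x},J(z-x)\big)\,dM_t+O(1/t).
\end{equation}

Take $H=1$ and use \eqref{eq:moment}. We find that the distribution of $\gamma(0)$, and so of each $\gamma(s)$, converges to $\alpha\mu$ as $t\to\infty$. By the theorems of Arzel\`a--Ascoli and Prokhorov, along a sequence $t\to\infty$ the measures $\Pi_t$ converge to a measure $\Pi$. The test functions here are the bounded continuous functions which vanish for large $\|\gamma(0)\|$. The measure $\Pi$ is shift invariant, and under it $\gamma(0)$ has distribution $\alpha\mu$. For $\Pi$-almost every $(\gamma,\xi)$,
\[
\gamma([0,\infty))\subset Y\qquad\text{and}\qquad\xi(\gamma(s)-\gamma(0))=s\quad\text{for all }s .
\]
In particular $\gamma$ is an isometric embedding. Lipschitz curves in a reflexive space are differentiable almost everywhere. By shift invariance, $\dot\gamma(0)$ therefore exists $\Pi$-almost everywhere, and $\xi(\dot\gamma(0))=1$.

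\emph{Step 2: the stress tensor.} Disintegrate $\Pi=\alpha\int\Pi_x\,d\mu(x)$ with respect to $\gamma(0)$. Define operators on $X$, of norm at most $\alpha$, by
\[
T_t(x)v=t\int J(z-x)(v)\;(z-x)\,dm_{x,t}(z),\qquad
T(x)v=\alpha\int\xi(v)\,\dot\gamma(0)\,d\Pi_x .
\]
Let $v\in X$ and $\eta\in X^*$. By \eqref{eq:Pi} and shift invariance,
\[
\int\chi\;\eta(T_tv)\,d\mu
=\int\xi(v)\int_0^1\chi(\gamma(s))\,\eta(\dot\gamma(s))\,ds\;d\Pi_t+O(1/t).
\]
The integrand on the right is a test function, so this tends to $\int\chi\,\eta(Tv)\,d\mu$. By density,
\begin{equation}\label{eq:weak}
\int\eta(T_tb)\,d\mu\longrightarrow\int\eta(Tb)\,d\mu
\qquad\text{for every }b\in L^1(\mu;X).
\end{equation}

\emph{Step 3: $T$ fixes the directions of the lines.} For $x\in Y$ let $A_t(x)=\int z\,dm_{x,t}(z)$, so that $\|A_t(x)-x\|\le\alpha/t$. Let $\gamma$ be an isometrically embedded half-line in $Y$. For each $z$, the derivative of $\|z-\gamma\|$ equals $-J(z-\gamma)(\dot\gamma)$ almost everywhere. Differentiating the total mass of $m_{\gamma(s),t}$ gives $\int J(z-\gamma)(\dot\gamma)\,dm_{\gamma,t}=0$. Hence
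\[
(A_t\circ\gamma)'=t\int J(z-\gamma)(\dot\gamma)\;z\,dm_{\gamma,t}(z)=T_t(\gamma)\dot\gamma .
\]
The functions $\eta(T_t(\gamma)\dot\gamma-\dot\gamma)$ are thus uniformly bounded and have primitives of size $O(1/t)$. So they tend to zero weakly* in $L^\infty(0,1)$.

Let $g$ be a bounded Borel function on $\Gamma\times\mathcal B$ which vanishes for large $\|\gamma(0)\|$. Averaging over the shifts $s\in[0,1]$ and using dominated convergence, we obtain
\[
\int g\;\eta\big(T_t(\gamma(0))\dot\gamma(0)-\dot\gamma(0)\big)\,d\Pi\longrightarrow0 .
\]
Apply \eqref{eq:weak} with $b(x)=\int g\,\dot\gamma(0)\,d\Pi_x$. As $g$ and $\eta$ are arbitrary, $T(\gamma(0))\dot\gamma(0)=\dot\gamma(0)$ holds $\Pi$-almost everywhere.

\emph{Step 4: the trace.} Let $W(x)$ be the closed span of the support of the distribution of $\dot\gamma(0)$ under $\Pi_x$. For almost every $x$, the operator $T(x)$ is the identity on $W(x)$. Since $X^*$ is separable, $T(x)$ is a Bochner integral of rank one operators, and so it is compact. Thus $W(x)$ has finite dimension, and
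\[
\dim W(x)=\operatorname{tr}\big(T(x)|_{W(x)}\big)=\alpha\int\xi(\dot\gamma(0))\,d\Pi_x=\alpha .
\]

So $\alpha$ is an integer $m$. Given a bounded linear map $\varphi\colon X\to\R^m$ and independent open cones $C_1,\dots,C_m$, consider the set $A$ of those $x$ for which $\Pi_x\{\varphi(\dot\gamma(0))\in C_i\}>0$ for every $i$. Countably many such sets cover almost all of $Y$. By shift invariance, restricting the curves to the times $s\in[0,1]$ with $\varphi(\dot\gamma(s))\in C_i$ gives $m$ independent Alberti representations of $\mu\llcorner A$. Theorem~\ref{thm:BL} concludes the proof, as $\mu$ is comparable to $\Haus^m\llcorner Y$.
\end{proof}

From now on we write $m=\alpha$.

\begin{remark}\label{rem:tangent}
We record the standard consequences of rectifiability, see \cite{Ki,AK}. Both $\mu$ and $\Haus^m\llcorner Y$ have unit density almost everywhere, so they coincide. As $X$ is reflexive and $\mu$ is Ahlfors regular, at almost every $p\in Y$ the sets $(Y-p)/r$ converge, as $r\to0$, to an $m$-dimensional linear subspace $V_p$. We call such points \textbf{regular}. A Lipschitz map $P\colon Y\to\R^m$ has a differential $dP_p\colon V_p\to\R^m$ at almost every $p$. For any Haar measure $\Leb$ on $\R^m$, the area formula gives
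\begin{equation}\label{eq:area}
\Leb(P(A))\le\int_A\Jac(dP_p)\,d\mu(p).
\end{equation}
Here $\Jac(L)$, for a linear map $L$ on an $m$-dimensional normed space, is the ratio $\Leb(L(S))/\Haus^m(S)$.
\end{remark}

\section{The topology of almost flat isodiametric spaces}\label{sec:top}

We keep the assumptions of Section~\ref{sec:lines}.

\begin{definition}
A set $O\subset Y$ has the \textbf{$\varepsilon$-descent property} if, for all distinct $p,y\in O$ and all $s>0$, there is $p'\in Y$ with $\|p'-p\|=s$ and $p'-p\sim_\varepsilon y-p$.

An \textbf{$\varepsilon$-gauge} centred at $y\in Y$ is a convex $1$-Lipschitz function $\phi$ on $X$ with $\phi(y)=0$ and $\phi\ge(1-\varepsilon)\|\cdot-y\|$. We write $Y_\phi(c)=Y\cap\{\phi<c\}$.
\end{definition}

To \textbf{fill} a continuous map defined on the sphere $S^k$ means to extend it continuously to the $(k+1)$-ball.

\begin{lemma}\label{lem:fill}
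There are numbers $\frac12=\varepsilon_{-1}\ge\varepsilon_0\ge\varepsilon_1\ge\dots>0$, depending only on $\omega$, with the following property for each $k\ge0$. Suppose that $O$ has the $\varepsilon_k$-descent property, $\phi$ is an $\varepsilon_k$-gauge and $Y_\phi(c)\subset O$. Then every continuous map $f\colon S^k\to Y_\phi(c)$ can be filled in $Y_\phi(c)$.
\end{lemma}

\begin{proof}
Assume the statement in all dimensions less than $k$, and put $\varepsilon'=\varepsilon_{k-1}$. Choose $L\ge4/\varepsilon'$ and $\varepsilon=\varepsilon_k\le\varepsilon'$ such that $\omega(\varepsilon+2/L)\le\varepsilon'/4$. Let $y$ be the centre of $\phi$. Constants $C$ in this proof depend only on $k$ and $L$.

\emph{Step 1: descent.} We claim that if $p\in Y_\phi(c)$ and $0<s\le\|p-y\|/L$, then there is $p'\in Y$ with
\begin{equation}\label{eq:descent}
\|p'-p\|=s,\qquad\phi(p')\le\phi(p)-(1-\varepsilon'/4)s .
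\end{equation}
Take $p'$ from the descent property, and let $\xi$ be a subgradient of $\phi$ at $p'$. Then $\|\xi\|\le1$ and $\xi(p'-y)\ge\phi(p')\ge(1-\varepsilon)\|p'-y\|$. It follows that $\xi(p-y)\ge(1-\varepsilon-2/L)\|p-y\|$. Since $p-p'\sim_\varepsilon p-y$, Definition~\ref{def:uacs} gives
\[
\phi(p)-\phi(p')\ge\xi(p-p')\ge(1-\varepsilon'/4)s.
\]

\emph{Step 2: small spheres of lower dimension.} Let $i<k$ and $c'\le c$. Let $g\colon S^i\to Y_\phi(c')$ have image of diameter at most $\rho$, where $\rho>0$. We claim that $g$ has a filling in $Y_\phi(c')$ of diameter at most $C\rho$.

Fix $x$ in the image of $g$. We may assume that $c'\le\phi(x)+2\rho$. If $\|x-y\|\le L^2\rho$, then $Y_\phi(c')$ has diameter at most $C\rho$, and the induction hypothesis applies to $\phi$.

Otherwise, \eqref{eq:descent} gives $y'\in Y$ with $\|y'-x\|=L\rho$ and $\phi(x)-\phi(y')\ge(1-\varepsilon'/4)L\rho$. The function
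\[
\psi=\max\big\{\phi-\phi(y'),\ (1-\varepsilon')\|\cdot-y'\|\big\}
\]
is an $\varepsilon'$-gauge centred at $y'$. On $B(x,\rho)$ it equals $\phi-\phi(y')$, because $(1-\varepsilon'/4)L-1\ge(1-\varepsilon')(L+1)$. Hence $g$ takes values in $Y_\psi(c'-\phi(y'))$. This set is contained in $Y_\phi(c')\cap B(y',2(L+2)\rho)$, and the induction hypothesis applies to $\psi$.

\emph{Step 3: filling up to small holes.} Choose $c_1<c$ such that $f$ takes values in $Y_\phi(c_1)$, and let $s>0$ be small. Triangulate $S^k$ so that each simplex has image of diameter at most $s$. Suppose that $c_1\ge2Ls$. By \eqref{eq:descent}, we can move the image of each vertex by at most $s$ into $Y_\phi(c_1-s/2)$. Extending over the successive skeleta by Step~2, we obtain a map $f_1\colon S^k\to Y_\phi(c_1-s/2)$ within distance $Cs$ of $f$.

Repeat this, with a new triangulation each time, until the level is below $2Ls$. We obtain maps $f=f_0,f_1,\dots,f_N\equiv y$ into $Y_\phi(c_1)$, with consecutive maps $Cs$-close.

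Now take a triangulation of $S^k$ whose simplices have images of diameter at most $s$ under all the $f_l$. Place $f_l$ on $S^k\times\{l\}$. By Step~2, extend over the cells $\Delta\times[l,l+1]$ with $\dim\Delta<k$, in order of dimension. The result is a filling of $f$ in $Y_\phi(c_1)$, except that it is undefined inside finitely many $(k+1)$-cells, which we call holes. The boundary of each hole is mapped into a ball $U(y',\delta)$ with $y'\in Y_\phi(c_1)$ and $\delta=Cs$. For small $s$ the closures of these balls lie in $\{\phi<c\}$.

\emph{Step 4: iteration.} Apply Step~3 to the boundary of each hole, with the gauge $\|\cdot-y'\|$ and the level $\delta$. The new balls can be taken inside the old ones and with at most half the radius. Continue in this way. At each stage, extend the map over the current holes by coning, in $X$, to the centres of the corresponding balls. These maps converge uniformly. Since $Y$ is closed, their limit is a filling of $f$ in $Y_\phi(c)$.
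\end{proof}

Let $V=(\R^m,|\cdot|)$ be a normed space with modulus $\omega$. Its open balls are denoted by $D(v,r)$.

\begin{definition}[Flatness]
A continuous map $P$ from a metric space to $V$ is \textbf{$\theta$-flat at $(x,r)$} if
\[
\big|\,|Py-Pz|-d(y,z)\big|\le\theta r\qquad\text{for all }y,z\in U(x,r),
\]
and every point of $D(Px,0.9\,r)$ is at distance at most $\theta r$ from some point of $P(U(x,r))$.
\end{definition}

\begin{lemma}\label{lem:BU}
For every $\varepsilon>0$ the following holds if $\theta$ is small enough in terms of $\varepsilon$ and $\omega$. If $P\colon Y\to V$ is $\theta$-flat at $(o,1)$ and $x\in U(o,0.8)$, then $O=Y\cap U(x,\sqrt\theta)$ has the $\varepsilon$-descent property.
\end{lemma}

\begin{proof}
In this proof $a\sim b$ means $a\sim_{\theta'}b$, for some $\theta'$ which depends only on $\theta$ and $\omega$ and tends to zero with $\theta$. We use (A1) a bounded number of times.

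Put $h=1/20$. For each unit vector $v\in V$ choose $a(v)\in X$ such that $x+a(v)\in Y\cap U(o,1)$ and $|P(x+a(v))-Px-hv|\le\theta$. Then
\[
\|a(v)\|=h+O(\theta),\qquad\|a(v)-a(-v')\|=h|v+v'|+O(\theta).
\]
So $a(v)\sim-a(-v')$ if and only if $v\sim v'$. Consequently
\begin{equation}\label{eq:a}
a(-v)\sim-a(v),\qquad\text{and}\qquad a(v)\sim a(v')\iff v\sim v' .
\end{equation}

Every chord $b$ of $O$ satisfies $b\sim a(v)$ for some $v$. Indeed, Lemma~\ref{lem:prolong} prolongs $b$ to a point $z\in Y$ with $\|z-x\|=h+O(\sqrt\theta)$. If $v$ is the direction of $Pz-Px$, then $\|z-x-a(v)\|=O(\sqrt\theta)$.

Let $q\in O$ be regular. We claim that for every $v$ there is a nonzero $w\in V_q$ with $w\sim a(v)$. Take a triangulation of the unit sphere of $V_q$ which is symmetric about the origin and has mesh at most $\theta$. Each vertex $w_i$ is a limit of directions of chords of $O$, so $w_i\sim a(v_i)$ for some unit vector $v_i$. By \eqref{eq:a} we may assign opposite vectors to opposite vertices. Extend $w_i\mapsto v_i$ affinely over the simplices.

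If $w_i$ and $w_l$ belong to one simplex, then $v_i\sim v_l$ by \eqref{eq:a}. A functional norming $v_i$ is therefore close to $1$ on the whole image of that simplex. Hence each vector $u$ in that image is nonzero and satisfies $u\sim v_i$. After normalization we have an odd continuous map between two spheres of dimension $m-1$. By the Borsuk--Ulam theorem it is onto. So each $v$ satisfies $v\sim v_i$ for some $i$, and then $a(v)\sim w_i$. This proves the claim.

Finally, let $p,y\in O$ be distinct and let $s>0$. Choose regular points $q_n\to p$. By the above, $y-p\sim w_n$ for some $w_n\in V_{q_n}$. Hence there are chords $b_n\sim y-p$ starting at $q_n$ with $\|b_n\|\to0$. Prolong $b_n$ to a chord of length $s+O(\|b_n\|)$ by Lemma~\ref{lem:prolong}, and let $p'$ be a limit point of the endpoints.
\end{proof}

\begin{proposition}\label{prop:G}
There is $\theta=\theta(m,\omega)\in(0,1/100)$ with the following property. If $P\colon Y\to V$ is $\theta$-flat at $(o,1)$ and $Po=0$, then there is a continuous map $G\colon\overline{D(0,0.7)}\to Y\cap U(o,1)$ such that $P\circ G$ has degree one at every point of $D(0,0.6)$.
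\end{proposition}

\begin{proof}
Triangulate the closed ball with mesh at most $\theta$. Send each vertex $v$ to a point $G(v)\in U(o,1)$ with $|PG(v)-v|\le\theta$. Apply Lemma~\ref{lem:BU} with $\varepsilon=\varepsilon_{m-1}$, and Lemma~\ref{lem:fill} with the gauge $\|\cdot-x\|$. They show that spheres of dimension less than $m$ can be filled within $Y\cap U(x,r)$ whenever $x\in U(o,0.8)$ and $r\le\sqrt\theta$. For small $\theta$ we can thus extend $G$ over the successive skeleta, so that each simplex has image of diameter at most $C(m)\theta$. Then $|P\circ G-\mathrm{id}|\le C(m)\theta<0.1$.
\end{proof}

We fix this $\theta$, and \textbf{flat} will mean $\theta$-flat.

\section{Sets with Hausdorff density $1$ in uacs spaces}\label{sec:proof}

We return to the class $\T$. Let $\mathcal N$ be the family of $m$-dimensional normed spaces which belong to $\T$. It contains the tangent spaces $V_p$ of every $Y\in\T$, so it is nonempty. It is compact up to linear isometry, because $\T$ is closed. Its members have modulus $\omega$, as one sees by differentiating the embedding given by Proposition~\ref{prop:T}.

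Let $(q_i)_{i\ge1}$ be dense in the Euclidean unit sphere of $\R^m$. Given weights $w_i\in(2^{-i},2^{1-i})$, we call a map from a metric space to $\R^m$ \textbf{admissible} if it has the form
\[
P=\text{const}+\sum_iw_if_i\,q_i,
\]
where the $f_i$ are real $1$-Lipschitz functions which vanish at a common point. On a normed space, we say that $P$ is \textbf{linear admissible} if the constant is zero and the $f_i$ are linear. Limits of admissible maps are admissible.

\begin{lemma}\label{lem:select}
One can choose the weights, and a space $V=(\R^m,|\cdot|)\in\mathcal N$, so that the following hold when $\Leb$ is the measure $\Haus^m$ of $V$.
\begin{itemize}
\item[(a)] The identity of $V$ is linear admissible. Every admissible map is $m$-Lipschitz as a map into $V$.
\item[(b)] If $L=\sum w_i\xi_i\,q_i$ is linear admissible on a member of $\mathcal N$, then $\Jac(L)\le1$. If equality holds, then $L$ is an isometry onto $V$, and $\xi_i(L^{-1}q_i)=|q_i|$ for every $i$.
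\end{itemize}
\end{lemma}

\begin{proof}
For the moment, compute Jacobians with Lebesgue measure. Let $\mathcal J(w)$ be the largest Jacobian of a linear admissible map on a member of $\mathcal N$. It is attained by compactness, it is positive, and it is Lipschitz in each $w_i$. By Fubini's theorem for the product of the uniform probability measures, we can choose $w$ so that all partial derivatives $\partial_i\mathcal J(w)$ exist.

Let $L=\sum w_i\xi_i\,q_i$ be any maximizer. Replacing $\xi_i$ by another functional $\xi$ multiplies the determinant by $1+w_i(\xi-\xi_i)(L^{-1}q_i)$. Therefore $\xi_i$ norms $L^{-1}q_i$. If we keep the functionals fixed and vary $w_i$, then $\Jac(L)$ touches $\mathcal J$ from below at $w$. Hence
\[
\|L^{-1}q_i\|=\xi_i(L^{-1}q_i)=\partial_i\log\mathcal J(w).
\]
The right side does not depend on $L$, and the $q_i$ are dense. So all maximizers induce the same norm $|v|=\|L^{-1}v\|$ on $\R^m$. This defines $V$, and gives (b) and the first part of (a). Finally, $\sum w_i|q_i|=\operatorname{tr}(LL^{-1})=m$.
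\end{proof}

We fix these weights, together with $V$ and $\Leb$. Let $P$ be admissible on $Y\in\T$. Then $dP_p$ is linear admissible for almost every $p$, and \eqref{eq:area} gives
\begin{equation}\label{eq:short}
\Leb(P(A))\le\int_A\Jac(dP)\,d\mu\le\mu(A).
\end{equation}

\begin{proposition}\label{prop:rigid}
Let $Y\in\T$, and let $P\colon Y\to V$ be admissible and flat at $(o,1)$, with $Po=0$. Put $\nu=P_\#(\mu\llcorner U(o,1))$ and $D=D(0,1/2)$.
\begin{itemize}
\item[(a)] We have $\nu\ge\Leb$ on $D(0,0.6)$.
\item[(b)] If $\nu(D)\le\Leb(D)$, then $P$ maps $Y'=U(o,1)\cap P^{-1}(D)$ isometrically onto $D$.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:G}, the set $P(U(o,1))$ contains $D(0,0.6)$. So (a) follows from \eqref{eq:short}. Under the assumption of (b), we conclude that $\nu=\Leb$ on $D$ and that $\Jac(dP)=1$ almost everywhere on $Y'$.

We next show that $P$ has a locally Lipschitz inverse on $D$. Let $\Delta=D(v,\rho)$, where $D(v,(m+2)\rho)\subset D$, and consider the compact set $Z=Y'\cap P^{-1}(\overline\Delta)$. The closed $\rho$-neighbourhood of $Z$ lies in $U(o,1)$ and is mapped into $\overline{D(v,(m+1)\rho)}$. Its measure is therefore at most $(2(m+1)\rho)^m$, and a $3\rho$-separated subset of $Z$ has at most $(m+1)^m$ points. Splitting $Z$ into its classes of $\rho$-chain connected points, we obtain finitely many compact sets $Z_l$. They are at mutual distance greater than $\rho$ and have diameter at most $C(m)\rho$.

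Let $G$ be the map of Proposition~\ref{prop:G}. The preimages under $G$ of the open $\rho/2$-neighbourhoods of the $Z_l$ are disjoint, and they cover $(P\circ G)^{-1}(\overline\Delta)$. The degree of $P\circ G$ on each of them is constant over $\overline\Delta$, and these degrees add up to one. Hence $P(Z_l)=\overline\Delta$ for some $l$. By \eqref{eq:short},
\[
\mu(Z_l)\ge\Leb(\overline\Delta)=\mu(Z).
\]
The open set $(Y'\cap P^{-1}(\Delta))\setminus Z_l$ is thus null, and so it is empty. This shows that $Y'\cap P^{-1}(\Delta)$ has diameter at most $C(m)\rho$. Therefore $P\colon Y'\to D$ is a bijection with a locally Lipschitz inverse $H$.

By Lemma~\ref{lem:select}(b), $dH=(dP)^{-1}$ is an isometry almost everywhere. Since $D$ is convex, $H$ is $1$-Lipschitz. By the same lemma, $f_i\circ H$ has derivative $|q_i|$ in the direction $q_i$ almost everywhere. As $f_i$ is $1$-Lipschitz, $H$ does not shorten distances in the direction $q_i$. These directions are dense, so $H$ is an isometry.
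\end{proof}

We transfer this to the sets $K_j$.

\begin{lemma}\label{lem:approx}
Let $B(x,r)$ be an $\varepsilon$-good ball centred in $K_j$, and let $P\colon K_j\to V$ be admissible and flat at $(x,r)$. Put $\nu_{x,r}=P_\#\big(\mu_j\llcorner(K_j\cap U(x,r))\big)$ and $D=D(Px,r/2)$.
\begin{itemize}
\item[(a)] Let $\kappa,\tau>0$. If $\varepsilon$ is small enough in terms of $\kappa$ and $\tau$, then $\nu_{x,r}(Q)\ge(1-\tau)\Leb(Q)$ for every cube $Q\subset D$ with $\diam Q\ge\kappa r$.
\item[(b)] There is $\eta>0$ such that, if $\varepsilon\le\eta$ and $\nu_{x,r}(D)\le(1+\eta)\Leb(D)$, then $P$ is flat at $(x,r/4)$.
\end{itemize}
The thresholds do not depend on $j$, $x$, $r$ or $P$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\varepsilon\to0$, and with $\eta\to0$ in case (b). After rescaling and passing to a subsequence, we obtain $Y\in\T$ and an admissible map on $Y$ which is flat at $(o,1)$. Recall that the measure of an open set is lower semicontinuous under weak convergence.

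In case (a) we may assume that the rescaled cubes converge. The interior of the limit cube then violates Proposition~\ref{prop:rigid}(a).

In case (b), Proposition~\ref{prop:rigid}(b) applies. So the limit map is an isometry from $U(o,1/3)$ onto $D(0,1/3)$. The counterexamples are then eventually flat at $(x,r/4)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:T} and~\ref{prop:rect}, $\alpha=m$ is an integer, so the $K_j$ are purely unrectifiable. We shall find a subset of some $K_j$ which has positive measure and is locally bi-Lipschitz equivalent to a subset of $V$.

Take $\eta$ from Lemma~\ref{lem:approx}(b). Choose $c\in(0,1/3)$ and then $\tau>0$ with
\[
(1+3c)^m\le1+\eta/2,\qquad(1+2\cdot10^m/\eta)(1+5^m)\tau\le1/4 .
\]
Choose $\varepsilon\le\eta$ so that Lemma~\ref{lem:approx}(a) holds with $\kappa=c/128$. Fix a finite union $\Omega$ of half-open dyadic cubes of equal size, with $D(0,2)\subset\Omega\subset D(0,5/2)$.

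\emph{Step 1: the stopping time.} Since $V\in\T$, there is a sequence of good balls whose rescalings converge to $V$. By Lemma~\ref{lem:select}(a), there are admissible maps on these rescalings which converge to the identity. We take a term far along this sequence and rescale so that the ball is $B(x_0,1)$. We write $K$, $\mu$ and $P$ for the corresponding set $K_j$, measure $\mu_j$ and map, with $Px_0=0$. Put $\nu=P_\#\big(\mu\llcorner(K\cap B(x_0,4))\big)$. We may assume that
\[
\mu(K\cap B(x_0,1))\ge1,\qquad\nu(\Omega)\le\Leb(\Omega)+\tau .
\]

For $x\in K\cap B(x_0,3)$, let $r(x)$ be the infimum of those $4^{-k}$ such that, for all $0\le i\le k$, the ball $B(x,4^{-i})$ is $\varepsilon$-good and $P$ is flat at $(x,4^{-i})$. Define a $1$-Lipschitz function on $V$ by
\[
\rho(v)=\inf\big\{r(x)+|v-Px|:\ x\in K\cap B(x_0,3)\big\}.
\]
By going far enough along the sequence, we can make $\sup r$ and $\sup_\Omega\rho$ as small as we wish.

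Let $F_1$ be the set of $x\in K\cap B(x_0,1)$ for which some ball $B(x,r)$ with $r\le1$ is not $\varepsilon$-good. By the $5r$-covering lemma and \eqref{eq:K},
\[
\mu(F_1)\le C(m)\,\varepsilon^{-m-1}\mu\big(B(x_0,1+1/\varepsilon)\setminus K\big).
\]
So we may also assume that $\mu(F_1)\le1/4$. Let $F_2$ be the set of the remaining points of $K\cap B(x_0,1)$ which have $r(x)>0$.

\emph{Step 2: no mass is missing.} Call Whitney cubes the maximal dyadic cubes $Q\subset\Omega$ with $\diam Q\le c\inf_Q\rho$. They partition $\Omega\cap\{\rho>0\}$. Since $\rho$ is small, their parents lie in $\Omega$, and maximality gives $\diam Q\ge\frac c4\sup_Q\rho$.

Let $Q$ be a Whitney cube and $v\in Q$. Choose $x$ with $r(x)+|v-Px|<2\rho(v)$, and choose $r=4^{-k}$ in $[8\rho(v),32\rho(v))$. Then $B(x,r)$ is $\varepsilon$-good and $P$ is flat at $(x,r)$. Moreover $Q\subset D(Px,r/2)$ and $\diam Q\ge\kappa r$. Lemma~\ref{lem:approx}(a) gives
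\[
\nu(Q)\ge(1-\tau)\Leb(Q).
\]
If $\rho(v)=0$, the same argument applies to every small dyadic cube $Q\ni v$, with $\diam Q$ in place of $\rho(v)$. By differentiation, $\nu\ge(1-\tau)\Leb$ on $\Omega\cap\{\rho=0\}$.

We can therefore define a nonnegative measure $\lambda$ on $\Omega$ as follows. On $\{\rho=0\}$ it equals $\nu-(1-\tau)\Leb$. On each Whitney cube $Q$ it is uniform, with mass $\nu(Q)-(1-\tau)\Leb(Q)$. Its total mass is
\[
\lambda(\Omega)=\nu(\Omega)-(1-\tau)\Leb(\Omega)\le(1+5^m)\tau .
\]

\emph{Step 3: stopping costs mass.} Let $x\in F_2$ and put $D_x=D(Px,r(x)/2)$. The map $P$ is flat at $(x,r(x))$ but not at $(x,r(x)/4)$. By Lemma~\ref{lem:approx}(b), $\nu(D_x)>(1+\eta)\Leb(D_x)$.

Let $\widetilde D_x$ be the union of $D_x$ and the Whitney cubes which meet it. Since $\rho\le\frac32r(x)$ on $D_x$, we have $\widetilde D_x\subset(1+3c)D_x\subset2D_x\subset\Omega$. Hence
\[
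\lambda(2D_x)\ge\lambda(\widetilde D_x)\ge\nu(\widetilde D_x)-\Leb(\widetilde D_x)\ge\tfrac\eta2\Leb(D_x).
\]
Put $S=\bigcup_{x\in F_2}\widetilde D_x$. The $5r$-covering lemma, applied to the balls $2D_x$, gives $\Leb(S)\le(2\cdot10^m/\eta)\lambda(\Omega)$. The set $S$ consists of whole Whitney cubes and a Borel subset of $\{\rho=0\}$. Therefore
\[
\mu(F_2)\le\nu(S)\le\Leb(S)+\lambda(\Omega)\le1/4 .
\]

\emph{Step 4: conclusion.} The set $F$ of points $x\in K\cap B(x_0,1)$ with $r(x)=0$ has outer measure at least $1/2$. Let $x,y\in F$ with $0<d(x,y)<1$, and choose $k$ with $4^{-k-1}\le d(x,y)<4^{-k}$. Flatness at $(x,4^{-k})$ gives
\[
\big|\,|Px-Py|-d(x,y)\big|\le4\theta\,d(x,y).
\]
So $F$ is a finite union of bi-Lipschitz images of subsets of $V$. This contradicts the pure unrectifiability of $K$.
\end{proof}

\section{The case of homogeneous groups}\label{sec:groups}

The linear structure of the ambient spaces was used only to obtain the embedding in Proposition~\ref{prop:T}. This allows us to extend the main theorem of \cite{JM} to non-Euclidean first layers, and to lower densities close to $1$.

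Let $\mathbb G=V_1\oplus\dots\oplus V_s$ be a homogeneous group, with a norm $|\cdot|$ on each layer. In exponential coordinates, $(ab)_l=a_l+b_l+Q_l(a,b)$, where $Q_l$ depends only on the lower layers. Put
\[
\|a\|=\max_l\epsilon_l|a_l|^{1/l}.
\]
Here $\epsilon_1=1$, and the other $\epsilon_l$ are chosen successively so small that $\epsilon_l^l|Q_l(a,b)|\le\sum_{i=1}^{l-1}\|a\|^i\|b\|^{l-i}$. Then
\begin{equation}\label{eq:box}
\epsilon_l^l\,|(ab)_l|\le\sum_{i=0}^l\|a\|^i\|b\|^{l-i},
\end{equation}
so $\|\cdot\|$ is a homogeneous norm.

\begin{corollary}
Suppose that the norm of $V_1$ is uacs, for instance differentiable away from the origin. Then for every $\alpha>0$ there is $\sigma<1$ such that conditions (i), (ii) and (iii) of Theorem~\ref{thm:main} are equivalent for Borel subsets of $(\mathbb G,\|\cdot\|)$ of positive and finite $\Haus^\alpha$-measure.
\end{corollary}

\begin{proof}
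Define $\T$ as before. Using translations and dilations, we realize each $Y\in\T$ as a closed subset of $\mathbb G$. Let $x_0,x_1\in Y$ be distinct; after a dilation their distance is $1$. Take $x_2$ from the first part of Lemma~\ref{lem:prolong}, and put $a=x_0^{-1}x_1$ and $b=x_1^{-1}x_2$. Then $\|a\|=\|b\|=1$ and $\|ab\|=2$.

For $l\ge2$ the right side of \eqref{eq:box} is $l+1<2^l$. Hence $|a_1+b_1|=2$, which forces $|a_1|=1$. So the projection to $V_1$ is an isometric embedding of $Y$. Proposition~\ref{prop:T} therefore holds, and the rest of the proof is unchanged.
\end{proof}

\section{Discussion of the remaining norms}\label{sec:disc}

Theorem~\ref{thm:main} does not settle the question for all norms. By compactness, a norm on $\R^n$ fails to be uacs exactly when its unit sphere contains a segment whose endpoints have different sets of supporting hyperplanes. Corners alone are thus harmless, and so are flat faces alone. What remains is the case of a flat face which ends at a corner, as in $\ell^1_n$ and $\ell^\infty_n$.

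For these norms the argument stops at Lemma~\ref{lem:prolong}, because successive prolongations of a chord can turn. For example, the boundary of the square $[0,1]^2$ in $\ell^1_2$ is a closed curve which is locally isometric to a line. It has the isodiametric property with $\alpha=1$ at all small scales, and yet it contains no half-line. Products of such curves give the same phenomenon in every integer dimension. These examples are rectifiable, so they do not contradict the expected statement. They do show that, for general norms, the lines of Section~\ref{sec:lines} cannot be obtained from the isodiametric property at one scale alone.

\end{document}
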